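\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\mcD}{\mathcal D}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcH}{\mathcal H}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcT}{\mathcal T}
\newcommand{\delbar}{\overline{\partial}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Met}{Met}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
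\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Bubbling thresholds and asymptotics of the Hermitian-Yang-Mills flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the logarithmic growth of the Hermitian-Yang-Mills flow on every slope semistable vector bundle over a smooth projective variety of any dimension, with no assumption on the singularities of the Jordan-H\"older filtration. It is given by the filtration of least norm satisfying two conditions. The first is the splitting condition of Haiden-Katzarkov-Kontsevich-Pandit. The second is a lower bound on a new invariant of singularities, the bubbling threshold. The main step is to show that degenerating metrics of bounded mean curvature are asymptotically semialgebraic, uniformly across the bubbling set and independently of the K\"ahler metric.
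\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Donaldson-Uhlenbeck-Yau \cite{Don85,Don87,UY86}, a holomorphic vector bundle carries a Hermite-Einstein metric exactly when it is polystable. On a bundle which is semistable but not polystable, the Hermitian-Yang-Mills flow escapes to infinity in the space of metrics, and one would like to read off its direction and speed from algebraic geometry.

Haiden-Katzarkov-Kontsevich-Pandit did this over Riemann surfaces \cite{HKKP18}, as part of their work on categorical K\"ahler geometry \cite{HKKP23,HKKP26}. There the logarithm of the metric is a combination of \(\log t, \log\log t, \dots\), with coefficients determined by the lattice of subbundles of the same slope. They anticipated an extension to higher dimensions, valid outside a set of codimension two. Lam \cite{Lam26} proved one when the Jordan-H\"older quotients are locally free, in which case the flow can be studied in a finite-dimensional slice through its smooth limit. In general the curvature concentrates along a singular subvariety, the limit is a reflexive sheaf, and that slice is not available.

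In this paper we determine the coefficient of \(\log t\) without any hypothesis on the singularities. Let \(X\) be a smooth connected projective variety of dimension \(n \ge 2\), with an arbitrary K\"ahler metric \(\omega\), and let \(E\) be a slope semistable vector bundle of rank \(r\). The flow is
\[h^{-1}\partial_t h = -2K_h, \qquad K_h = i\Lambda_\omega F_h - c_E\id,\]
where the constant \(c_E\) makes \(\int \tr K_h = 0\). We call \(K_h\) the \emph{mean curvature}.

A \emph{filtration} \(\mcF\) is an increasing right-continuous family \((\mcF_w)_{w \in \R}\) of saturated subsheaves, equal to \(0\) for \(w \ll 0\) and to \(E\) for \(w \gg 0\). Its norm is given by \(\|\mcF\|^2 = \sum_w w^2\rk(\mcF_w/\mcF_{<w})\). The \(\mcF_w\) are subbundles outside a subvariety \(Z_\mcF\) of codimension at least two. Given a reference metric \(h_0\), let \(v_\mcF\) be the endomorphism over \(X \setminus Z_\mcF\) which equals \(w\) on \(\mcF_w \cap \mcF_{<w}^\perp\).

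Let \(\mcL\) be the lattice consisting of \(0\) and the saturated subsheaves with the same slope as \(E\). Following \cite{HKKP23}, we call \(\mcF\) \emph{paracomplemented} if every \(\mcF_w\) lies in \(\mcL\) and every \((\mcF_w/\mcF_{w-1})^{**}\) is polystable or zero.

We attach to each filtration a number \(\theta(\mcF) \in [0, \infty]\), its \emph{bubbling threshold} (Definition \ref{def:threshold}). Briefly, one smooths the singular metrics \(h_0t^{v_\mcF}\) to metrics of bounded mean curvature. Near \(Z_\mcF\) there is a region on which the determinants of the \(\mcF_w\) are abnormally short, and its \((2n-2)\)-dimensional Hausdorff content decays like \(t^{-\theta(\mcF)}\). This is analogous to the definition of the log canonical threshold by volumes of sublevel sets. We will see that \(\theta(\mcF)\) depends only on \((X, E, \mcF)\).

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:main-intro}
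Among the paracomplemented filtrations with \(\theta \ge 1\) there is a unique one \(\mcF\) of least norm. Every solution of the Hermitian-Yang-Mills flow on \(E\) satisfies
\[\log(h_0^{-1}h(t)) = \log(t)\,v_\mcF + o(\log t),\]
uniformly on compact subsets of \(X \setminus Z_\mcF\). Moreover, \(\log|e|^2_{h(t)}/\log t\) converges for every non-zero vector \(e\) in every fibre, including the fibres over \(Z_\mcF\). The filtration and these limits depend on \(\omega\) only through \(\mcL\).
\end{theorem}

A filtration by subbundles has \(\theta = \infty\), so the new condition is vacuous in the setting of \cite{Lam26}. In general it cannot be dropped, and it detects singularities of arbitrarily high codimension.

\begin{theorem}[Section \ref{sec:example}]\label{thm:example}
Let \(n \ge 3\) and \(d \ge 1\). Let \(Z\) be the projective cone over a smooth complete intersection of two hypersurfaces of degree \(d\) in \(\P^{n-1}\). There is a smooth projective \(n\)-fold \(X \supset Z\), and a vector bundle \(0 \to \mcO \xrightarrow{s} E \to I_Z \to 0\), such that on \(X \setminus Z\), for every K\"ahler metric,
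\[|s|^2_{h(t)} = t^{-w + o(1)}, \qquad w = \max\Big\{1, \frac{d}{n-1}\Big\}.\]
\end{theorem}

Here \(\mcL\) is always the chain \(0 \subset \mcO \subset E\), whose weight filtration has \(w = 1/2\). So the lattice of subobjects modulo codimension two does not determine the asymptotics, contrary to the expectation stated after \cite[Theorem 1.1]{Lam26}.

The finite-dimensional slice is replaced by the following result, which needs no stability assumption. Choose a very ample \(L\) with \(E \otimes L\) globally generated. Each hermitian inner product \(q\) on \(H^0(E \otimes L)\) gives a Fubini-Study metric \(h_q\) on \(E\). Let \(k_q\) be the result of running the flow from \(h_q\) for unit time. The \(k_q\) have uniformly bounded mean curvature. Conversely, every sequence of metrics with bounded mean curvature has a subsequence of this form, up to a bounded factor (Lemma \ref{lem:fs-converse}).

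\begin{theorem}[Theorem \ref{thm:tame}]\label{thm:tame-intro}
Fix \(q_0\) and \(b, \epsilon > 0\). There is a semialgebraic function \(\Phi(t, q, e)\), taking finitely many values and independent of \(\omega\), such that
\[\big|\log|e|^2_{k_q} - \Phi(t, q, e)\log t\big| \le \epsilon\log t\]
for all large \(t\), all \(q\) with \(t^{-b}q_0 \le q \le t^bq_0\), and all \(e \in E\) with \(|e|_{h_{q_0}} = 1\).
\end{theorem}

The approximations are built from \(h_q\) by an explicit finite recursion over polynomial discs, which involves no differential equation. Theorem \ref{thm:tame-intro} allows us to pass from almost Hermite-Einstein metrics given along one sequence of scales to equally good metrics at all large scales. This is what prevents the direction of the flow from oscillating.

\subsection{Prior work}

The limit of the flow of connections was identified by Daskalopoulos-Wentworth \cite{DW04} on surfaces, and by Jacob \cite{Jac15} and Sibley \cite{Sib15} in general. Sibley-Wentworth \cite{SW15} identified the bubbling set. The closest results on the growth of the metric are \cite{HKKP18,Lam26}, which give all of the iterated logarithms when there are no singularities. The description of weight filtrations as norm minimisers is developed by Ib\'a\~nez N\'u\~nez \cite{IN24}.

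Chen-Sun \cite{CS20,CS21} showed that the tangent cone of a single singular Hermitian-Yang-Mills connection is determined algebraically. We use their classification of cones, and their idea of controlling growth rates through the rationality of slopes. Theorem \ref{thm:tame-intro} concerns all points and scales of a degenerating family at once. Related questions about bubbling of K\"ahler-Einstein metrics are raised in \cite{Sun23,dBS23}, and algebraic limits of connections on surfaces are studied in \cite{Zho26}.

We also use the Grauert-M\"ulich theorem for rational curves of Patel-Riedl-Tseng \cite{PRT20}. Iterated analytic discs come from pluripotential theory \cite{Pol91,BuS92}. The proof of Lemma \ref{lem:fs-converse} follows the method of \cite{Li93,GSTW21}, and Fubini-Study rays attached to filtrations are studied in \cite{HK18}. The last step of Theorem \ref{thm:main} is modelled on the uniqueness of Moreau's sweeping process \cite{Mor77}.

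\subsection{Outlook}

Our error term is \(o(\log t)\), and we do not determine the lower order terms. We also do not treat unstable bundles or non-projective manifolds. It would be interesting to have a formula for \(\theta\) in terms of log discrepancies, and to know whether the weights in Theorem \ref{thm:main-intro} are always rational.

\subsection{Organisation}

Section \ref{sec:flow} collects the basic estimates, and Section \ref{sec:tame} the real algebraic geometry. Theorem \ref{thm:tame-intro} is proved in Section \ref{sec:discs}. We define the bubbling threshold in Section \ref{sec:threshold}. In Section \ref{sec:stationary} we show that the two conditions in Theorem \ref{thm:main-intro} characterise the rays which the flow leaves almost fixed. Theorems \ref{thm:main-intro} and \ref{thm:example} are proved in Sections \ref{sec:asymptotics} and \ref{sec:example}.

\subsection{Notation}

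We write \(T = \log t\) throughout. Constants \(C\) are independent of \(t\). Integrals over \(X\) use the probability measure proportional to \(\omega^n\), and \(\Delta = 2i\Lambda_\omega\partial\delbar\). Changing \(h_0\) changes \(h_0t^{v_\mcF}\) by a factor which is locally bounded off \(Z_\mcF\), so we take \(h_0\) to be a Fubini-Study metric. For \(\Omega \subseteq X\), the \emph{content} \(\mcH(\Omega)\) is the infimum of \(\sum\rho_j^{2n-2}\) over covers of \(\Omega\) by balls of radii \(\rho_j\).

\section{Hermitian-Yang-Mills flow}\label{sec:flow}

\subsection{Basic estimates}

Let \(\Met\) be the space of smooth metrics on \(E\), and \(P_\tau\) the time \(\tau\) map of the flow. Let \(\delta(h, k)\) be the pointwise Hilbert-Schmidt norm of \(\log(h^{-1}k)\), and let \(d_p(h, k) = \|\delta(h, k)\|_{L^p}\).

\begin{proposition}[\cite{Don85,Kob87,Sim88}]\label{prop:standard}\leavevmode
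\begin{enumerate}[(i)]
\item The flow exists for all time, and \(\frac{d}{d\tau}\|K\|_2^2 = -2\|\nabla K\|_2^2\). Both \(|K_{P_\tau h}|\) and \(\delta(P_\tau h, P_\tau k)\) are subsolutions of the heat equation. Hence \(P_\tau\) does not increase any \(d_p\), and
\[\|K_{P_1h}\|_\infty \le C\|K_h\|_1, \qquad d_p(P_\tau h, h) \le 2\tau\|K_h\|_p.\]
\item We have \(\Delta\delta(h, k) \ge -2|K_h| - 2|K_k|\) and \(\|F_h\|_2 \le C(1 + \|K_h\|_2)\).
\item The space \((\Met, d_2)\) is CAT(0). The Donaldson functional \(M\), normalised by \(M(h_0) = 0\), is geodesically convex with gradient \(K_h\).
\end{enumerate}
\end{proposition}

A family of metrics \(k = k(t)\), indexed by an unbounded set of \(t > 1\), is \emph{tempered} if \(\|K_k\|_\infty = O(1)\) and \(d_\infty(k, h_0) = O(T)\). By (ii) and Green's formula, metrics of bounded mean curvature satisfy
\begin{equation}\label{eq:sup-distance}
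d_\infty(k, k') \le d_1(k, k') + O(1).
\end{equation}

On sections of any hermitian holomorphic bundle, \(\nabla^*\nabla = 2\delbar^*\delbar + i\Lambda_\omega F\). For \(s\) holomorphic and \(a \ge 0\) this gives
\begin{equation}\label{eq:bochner}
\Delta|s|^2 = 2|\nabla s|^2 - 2\langle i\Lambda_\omega Fs, s\rangle, \qquad \Delta\log(|s|^2 + a) \ge -2|\Lambda_\omega F|.
\end{equation}
If \(\Lambda_\omega F\) is bounded, it follows that for Lipschitz functions \(\chi\),
\begin{equation}\label{eq:mean-value}
\sup\log|s|^2 \le \int\log|s|^2 + C, \qquad \int\chi^2|\nabla s|^2 \le C\|\chi\|^2_{W^{1,2}}\sup|s|^2.
\end{equation}

\begin{lemma}\label{lem:smoothing}
If \(d_2(P_\tau h, h) \le D\) for all \(\tau \le \tau_0\), then \(\|K_{P_{\tau_0}h}\|_2 \le 2D/\tau_0\).
\end{lemma}

\begin{proof}
Let \(e(\tau) = \|K_{P_\tau h}\|_2\), which is non-increasing. By convexity,
\[2\tau e(2\tau)^2 \le M(P_\tau h) - M(P_{2\tau}h) \le De(\tau).\]
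So \(u(\tau) = \tau e(\tau)\) satisfies \(u(2\tau)^2 \le 2Du(\tau)\). Take the supremum over \(2\tau \le \tau_0\).
\end{proof}

\begin{lemma}\label{lem:gradient}
Suppose \(\|K_k\|_\infty \le b\) and \(d_\infty(k, h_0) \le bT\), with \(t \ge 2\). In a fixed local holomorphic frame, \(|k^{-1}\partial k| \le t^C\) on compact subsets, with \(C\) independent of \(k\) and \(t\).
\end{lemma}

\begin{proof}
Let \(\mcT = k^{-1}\partial k\), so that \(\delbar\mcT = F_k\). The Bianchi and Weitzenb\"ock identities give \(\nabla^*\nabla\mcT = c\,\partial_kK_k + O(|\mcT|)\), with \(c\) a universal constant. The function \(u = (1 + |\mcT|^2)^{1/2}\) satisfies \(u^2|\nabla(\mcT/u)|^2 \le |\nabla\mcT|^2 - |\nabla u|^2\). Moving the derivative off \(K_k\), we get
\[\Delta u \ge u|\nabla(\mcT/u)|^2 - C|\nabla(\mcT/u)| - Cu + \operatorname{div}\beta \ge -Cu + \operatorname{div}\beta, \qquad |\beta| \le C.\]
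By \cite[Theorem 8.17]{GT}, \(u\) is locally bounded by a multiple of its \(L^2\) norm. That norm is at most \(t^C\), by the second inequality of \eqref{eq:mean-value} applied to the frame.
\end{proof}

\begin{theorem}[Uhlenbeck \cite{UY86,CW21}, Bando-Siu {\cite[Theorem 2]{BS94}}]\label{thm:uhlenbeck}
Consider a sequence of Chern connections of fixed rank, over a manifold with smoothly converging K\"ahler metrics. Suppose that \(|\Lambda F|\) and \(\int|F|^2\) are locally uniformly bounded. After unitary gauge transformations, a subsequence converges weakly in \(W^{1,p}_{\mathrm{loc}}\) for all \(p\), hence in \(C^0_{\mathrm{loc}}\), outside a closed set \(\Sigma\) of locally finite \((2n-4)\)-dimensional measure. The limiting holomorphic bundle extends to a reflexive sheaf, and its holomorphic sections extend over \(\Sigma\). If \(\Lambda F \to 0\), the limit is an admissible Hermitian-Yang-Mills connection.
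\end{theorem}

The extension theorem is stated in \cite{BS94} for smooth metrics with square-integrable curvature. It applies here because a \(W^{2,p}_{\mathrm{loc}}\) metric can be smoothed off \(\Sigma\) while keeping this property.

\subsection{Fubini-Study metrics}

Let \(L\) be very ample, with a fixed Fubini-Study metric, and suppose that \(V = H^0(E \otimes L)\) generates \(E \otimes L\). An inner product \(q\) on \(V\) induces a quotient metric \(h_q\) on \(E\), through \(V \otimes L^{-1} \to E\). Put
\[k_q = P_1h_q, \qquad \psi_q = -\log\det(h_0^{-1}h_q).\]
The quotient metric on \(E \otimes L\) has semipositive curvature. So \(\|K_{h_q}\|_1\) and \(\|K_{k_q}\|_\infty\) are bounded, and \(\psi_q\) is \(C\omega\)-plurisubharmonic, uniformly in \(q\).

\begin{lemma}\label{lem:fs}
Uniformly in \(q\), we have \(\delta(k_q, h_q) \le \sup\psi_q - \psi_q + C\). In particular \(d_2(k_q, h_q) \le C\), and the mean of \(\delta(k_q, h_q)\) over a coordinate sphere of radius \(\rho\) is at most \(C(1 + |\log\rho|)\).
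\end{lemma}

\begin{proof}
For \(s \in V\) we have \((\partial_\tau - \Delta)|s|^2 \le C|s|^2\) along the flow. So \(|s|^2_{k_q} \le Cq(s)\), which means \(k_q \le Ch_q\). Hence \(\delta(k_q, h_q) \le \log\det(k_q^{-1}h_q) + C\). The function \(\log\det(h_0^{-1}k_q)\) has bounded Laplacian and mean \(-\int\psi_q\), which gives the first claim. The others follow from the compactness of sup-normalised \(C\omega\)-plurisubharmonic functions, and the convexity in \(\log\rho\) of spherical means of plurisubharmonic functions.
\end{proof}

\begin{lemma}\label{lem:fs-converse}
Suppose \(\|K_{k_j}\|_\infty\) is bounded, and let \(q_j\) be the \(L^2\) inner product of \(k_j\) on \(H^0(E \otimes L^m)\). Along a subsequence, \(d_\infty(k_j, k_{q_j})\) is bounded for each sufficiently large \(m\).
\end{lemma}

\begin{proof}
By \eqref{eq:mean-value}, \(q_j\)-unit sections are uniformly bounded, so \(k_j \le Ch_{q_j}\). Let \(E_\infty\) be a limit given by Theorem \ref{thm:uhlenbeck}. Along a diagonal subsequence, orthonormal bases converge for each \(m\) to an orthonormal basis of a subspace \(V_m \subseteq H^0(E_\infty \otimes L^m)\), and \(H^0(L)V_m \subseteq V_{m+1}\). The images of \(V_m \otimes L^{-m}\) in \(E_\infty\) therefore increase, and are eventually equal to a fixed coherent subsheaf \(E'\). As \(h^0(E' \otimes L^m) \ge h^0(E \otimes L^m)\), the rank of \(E'\) is \(r\).

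So for large \(m\) there is a point at which \(u_j = \log\det(h_{q_j}^{-1}k_j)\) is bounded below. Since \(\Delta u_j \ge -C\), the mean of \(u_j\) is bounded below. Hence \(d_1(k_j, h_{q_j})\) is bounded. Apply Lemma \ref{lem:fs} and \eqref{eq:sup-distance}.
\end{proof}

\subsection{Subsheaves}\label{subsec:subsheaves}

A saturated subsheaf \(S\) of rank \(p\) defines a holomorphic section \(\sigma_S\) of \(\Lambda^pE \otimes (\det S)^{-1}\). We give \(\det S\) a Hermite-Einstein metric. Given a metric \(k\) on \(E\), we always scale \(\sigma_S\) so that \(\sup|\sigma_S|_k = 1\). The orthogonal projection \(\pi_S\) satisfies \(|\sigma_S||\delbar\pi_S| \le |\nabla\sigma_S|\). The endomorphism \(|\sigma_S|^2\pi_S\) is a contraction of \(\sigma_S \otimes \sigma_S^*\), so it is smooth on \(X\). If \(S \in \mcL\), the bundle containing \(\sigma_S\) has \(|\Lambda_\omega F| \le C|K_k|\), and the Chern-Weil formula reads
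\begin{equation}\label{eq:chern-weil}
\|\delbar\pi_S\|_2^2 = \int\tr(K_k\pi_S).
\end{equation}

Let \(0 = E_0 \subset \dots \subset E_l = E\) be a Jordan-H\"older filtration, with stable quotients \(Q_i\) of ranks \(r_i\). Let \(Z\) be the set where some \(E_i\) is not a subbundle. By \cite[Theorems 2 and 3]{BS94}, \(Q_i\) has a Hermite-Einstein metric \(H_i\) on \(X \setminus Z\), for which local holomorphic sections of \(Q_i^{**}\) and \(Q_i^*\) are locally bounded on \(X\), and \(\det H_i\) is smooth. In particular the first inequality of \eqref{eq:mean-value} holds for holomorphic maps from \((Q_i, H_i)\) to a vector bundle. By the {\L}ojasiewicz inequality,
\begin{equation}\label{eq:log-poles}
\delta(H_i, h_0|_{Q_i}) \le C(1 + |\log\dist(\cdot, Z)|).
\end{equation}

\begin{lemma}\label{lem:stability}
Suppose \(\|K_{k_j}\|_\infty \to 0\), and fix \(i\). There are constants \(c_j > 0\) such that \(c_j^2k_j|_{Q_i} \to H_i\) in measure. There are also uniformly bounded maps \(g_j \colon (Q_i, H_i) \to (E, k_j)\), with image in \(E_i \cap E_{i-1}^\perp\), such that \(\nabla g_j \to 0\) and \(g_j^*g_j \to \id\) in \(L^2\).
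\end{lemma}

\begin{proof}
Let \(\sigma = \sigma_{E_{i-1}}\). Let \(\phi_j\) be the holomorphic map \(x \mapsto c_j\,x \wedge \sigma\) on \(Q_i\), with \(c_j\) chosen so that \(\|\phi_j\|_2^2 = r_i\). By \eqref{eq:bochner} and \eqref{eq:mean-value}, \(\phi_j\) is uniformly bounded, \(\nabla\sigma\) and \(\nabla\phi_j\) tend to zero in \(L^2\), and \(|\sigma| \to 1\) in \(L^2\). By Rellich's theorem, \(\phi_j^*\phi_j\) subconverges in \(L^2\) to a parallel endomorphism of \(Q_i\). This is a scalar by stability, and so it is the identity. As \(|\phi_j(x)| = c_j|\sigma||x|_{k_j}\), the first claim follows. For the second, contract \(\phi_j\) with \(\sigma^*\). The result is \(c_j|\sigma|^2\) times the orthogonal lift of \(Q_i\).
\end{proof}

\section{Tame functions}\label{sec:tame}

We refer to \cite{BCR98} for semialgebraic sets. We regard \(X\) and the total space of \(E\) as semialgebraic manifolds. Let \(Y \subseteq [2, \infty) \times \R^m\) be semialgebraic, with coordinates \((t, y)\).

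\begin{definition}
A bounded function \(\phi\) on \(Y\) is \emph{tame} if for every \(\epsilon > 0\) there is a semialgebraic function \(\Phi\), taking finitely many values, such that \(|\phi - \Phi| \le \epsilon\) for all sufficiently large \(t\), uniformly in \(y\).
\end{definition}

Bounded semialgebraic functions are tame. So is \(T^{-1}\log f\), if \(f\) is semialgebraic and \(t^{-C} \le f \le t^C\). A continuous function of finitely many tame functions is tame, as is a function which can be approximated by tame functions in the sense of the definition. By the Tarski-Seidenberg theorem, tameness is preserved by semialgebraic substitutions in \(y\), and by suprema and infima over some of the \(y\)-variables.

\begin{lemma}\label{lem:integration}
If \(\phi(t, y, x)\) is tame and measurable in \(x \in [0, 1]^a\), then \(\int\phi\,dx\) and \(T^{-1}\log\int t^\phi\,dx\) are tame.
\end{lemma}

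\begin{proof}
By induction, take \(a = 1\). By approximation, take \(\phi\) semialgebraic with finitely many rational values. Each level set in \(x\) is a union of boundedly many intervals, so its length is a semialgebraic function of \((t, y)\). Thus both integrals are semialgebraic.
\end{proof}

Continuous functions of \(x\) are tame. So we may also integrate over \(X\), or over a ball or a circle.

\begin{lemma}\label{lem:content-tame}
Let \(\Omega_{t,y} \subseteq X\) be a semialgebraic family of sets, and let \(A, N\) be positive integers. Define \(\mcH_{A,N}\) in the same way as \(\mcH\), but using only the radii \(\rho_j = t^{-j/N}\) with \(0 \le j \le AN\). Then \(T^{-1}\log(\mcH_{A,N}(\Omega_{t,y}) + t^{-1})\) is tame.
\end{lemma}

\begin{proof}
Bounded factors do not matter, so we may suppose that \(\Omega\) lies in the unit ball of \(\R^{2n}\). Let \(J = AN\). Put \(c_J(x) = \rho_J^{2n-2}\) if \(B(x, \rho_J)\) meets \(\Omega\), and \(c_J(x) = 0\) otherwise. Define
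\[c_j(x) = \min\Big\{\rho_j^{2n-2},\ \rho_{j+1}^{-2n}\int_{B(x, \rho_j)}c_{j+1}\Big\}, \qquad m_j = \rho_j^{-2n}\int c_j.\]
By Lemma \ref{lem:integration}, it suffices to show that \(m_0\) is comparable to \(\mcH_{A,N}(\Omega)\). To apply that lemma, one adds a very negative power of \(t\) to each integrand.

Cover \(B(x, \rho_j/2)\) by balls of radius \(\rho_{j+1}/2\) centred on a lattice, and average over translates of the lattice. Descending induction gives \(\mcH_{A,N}(\Omega \cap B(x, \rho_j/2)) \le Cc_j(x)\), and then \(\mcH_{A,N}(\Omega) \le Cm_0\). Conversely, \(m_0\) is monotone and subadditive in \(\Omega\), and \(m_j \le Cm_{j+1}\). If \(\Omega\) is a ball of radius \(\rho_j\), then \(c_j\) is supported in a ball of radius \(C\rho_j\), so \(m_0 \le Cm_j \le C\rho_j^{2n-2}\).
\end{proof}

\begin{lemma}\label{lem:transfer}
Let \(\phi_1, \dots, \phi_a\) be tame. Suppose \((t_j, y_j) \in Y\), with \(t_j \to \infty\) and \(\limsup_j\phi_i(t_j, y_j) < 0\) for each \(i\). Then there is a semialgebraic curve \(y(t)\) with \(\phi_i(t, y(t)) < 0\) for all \(i\) and all large \(t\).
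\end{lemma}

\begin{proof}
Approximate \(\phi_i\) by \(\Phi_i\) to within a small \(\epsilon\). The semialgebraic set where every \(\Phi_i < -\epsilon\) contains the tail of the sequence. Its projection to the \(t\)-axis therefore contains a half-line, over which we choose a semialgebraic section.
\end{proof}

\section{Holomorphic discs}\label{sec:discs}

The aim of this section is Theorem \ref{thm:tame-intro}. We show that on a random polynomial disc of high degree, a metric of bounded mean curvature is flat up to a small power of the ratio of scales which the disc crosses. So the metric at one scale can be recovered from the metric at a larger scale.

Cover \(X\) by finitely many unit balls, each contained in a ball of radius two which carries semialgebraic holomorphic coordinates and an algebraic frame of \(E\). Fix a point \(p\) in one of the unit balls, and a metric \(k\) with \(\|K_k\|_\infty \le b\). In this section constants may depend on \(b\), but not on \(p\) or \(k\). Write \(F = F_k\) and \(B_\rho = B(p, \rho)\), and put
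\[W = \sum_i(z_i - p_i)\frac{\partial}{\partial z_i}, \qquad \nu(\rho) = \rho + \rho^{2-2n}\int_{B_\rho}|\iota_WF|^2.\]

\subsection{Monotonicity and cones}

\begin{lemma}\label{lem:price}
There is \(\rho_0 > 0\) such that \(\int_{B_\rho}|F|^2 \le C\rho^{2n-4}\) for \(\rho \le \rho_0\), and \(\int_0^{\rho_0}\nu(\rho)\,d\rho/\rho \le C\).
\end{lemma}

\begin{proof}
This is the argument of Price \cite{Pri83}, as in \cite[Section 2.1]{CW21}, with an extra term \(\int\langle d^*F, \iota_YF\rangle\) in the first variation along a vector field \(Y\). The K\"ahler identities give \(d^*F = \pm d^c\Lambda F\), and hence \(d^*(\iota_{JY}F) = \pm\nabla_Y\Lambda F + O(|\nabla Y||F|)\). Integrating by parts twice bounds the extra term by \(C\int|\nabla Y||\Lambda F||F|\).

Take \(Y = \xi(u/\rho)u\partial_u\), where \(u\) is the geodesic distance from \(p\) and \(\xi\) is a decreasing cutoff function. Use \(|\Lambda F||F| \le \rho|F|^2 + C/\rho\). For \(\Theta(\rho) = \rho^{4-2n}\int\xi(u/\rho)|F|^2\) we obtain
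\[(1 + C\rho)\Theta'(\rho) \ge C^{-1}\rho^{3-2n}\int|\xi'(u/\rho)||\iota_{\partial_u}F|^2 - C\Theta(\rho) - C.\]
Integration bounds both \(\Theta\) and \(\int u^{4-2n}|\iota_{\partial_u}F|^2\). As \(F\) has type \((1,1)\), we have \(|\iota_WF| \le Cu|\iota_{\partial_u}F| + Cu^2|F|\), and the lemma follows.
\end{proof}

Suppose that \(\nu(\rho) \to 0\) along a sequence of triples \((k, p, \rho)\), and rescale \(B_\rho\) to the unit ball. Theorem \ref{thm:uhlenbeck} gives a limit which is Hermitian-Yang-Mills for a constant K\"ahler metric, and which satisfies \(\iota_WF = 0\). It is thus the restriction of a cone. By \cite[Section 2.2]{CS20}, every Hermitian-Yang-Mills cone is an orthogonal direct sum of sheaves
\begin{equation}\label{eq:cone}
(\pi^*G,\ |z|^{2\mu}\pi^*H).
\end{equation}
Here \(\pi \colon \C^n \setminus \{0\} \to \P^{n-1}\) is the projection, \(G\) is a stable reflexive sheaf with admissible Hermite-Einstein metric \(H\), and \(\mu = c_1(G)/\rk(G)\). The norm \(|z|\) is that of the limiting K\"ahler metric.

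From now on \(d\) is a multiple of \(r!\), so that \(d\mu\) is an integer. Constants \(C_d\) may depend on \(d\). We need the following form of the Grauert-M\"ulich theorem.

\begin{theorem}[{\cite[Proposition 3.1]{PRT20}}]\label{thm:gm}
Let \(G\) be a semistable torsion-free sheaf on projective space. Its pullback by a general map of degree \(d\) from \(\P^1\) is \(\bigoplus\mcO(b_i)\), with \(0 \le b_i - b_{i+1} \le 1\). In particular, \(|b_i - d\mu| \le \rk G\).
\end{theorem}

\begin{lemma}\label{lem:holonomy}
Let \(\Hol(z)\) be the holonomy around the circle \(p + e^{i\vartheta}(z - p)\). For \(\rho \le \rho_0\), the proportion of \(z \in B_\rho\) with \(\|\Hol(z)^d - 1\| > 1/4\) is at most \(C_d\nu(\rho)\).
\end{lemma}

\begin{proof}
Let \(u(z) = \|\Hol(z)^d - 1\|\). We may suppose that \(\nu(\rho)\) is small. The cone \eqref{eq:cone} has holonomy \(e^{-2\pi i\mu}\), and almost every circle misses \(\Sigma\). So by compactness, the mean of \(u\) over \(B_\rho\) is at most \(1/8\). The variation formula for holonomy bounds \(|\nabla u(z)|\) by \(C_d\) times the mean of \(|\iota_WF|\) over the circle. By the Poincar\'e inequality, the variance of \(u\) is at most \(C_d\nu(\rho)\).
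\end{proof}

\subsection{A maximum principle on random discs}

Let \(a = (a_0, \dots, a_d)\) be uniformly distributed in the unit ball of \((\C^n)^{d+1}\). For \(\varrho > 0\), set
\begin{equation}\label{eq:disc}
f(\zeta) = p + \varrho\sum_{i=0}^da_i\zeta^i, \qquad \Gamma(R) = \Big(\sum_{i=0}^dR^{2i}\Big)^{1/2}.
\end{equation}
By unitary invariance, \(f(\zeta)\) has the same law as \(p + \rho a_0\), where \(\rho = \varrho\Gamma(|\zeta|)\). This law is supported in \(B_\rho\), with density at most \(C_d\rho^{-2n}\).

For a section \(s\) of \(f^*E\) or \(f^*E^*\), let \(I_s(\tau)\) be the mean of \(|s|_k^2\) over the circle \(|\zeta| = e^\tau\). Let \(\mcD_\ell \ge 0\) be the least number such that
\[I_s(\tau') \le e^{\mcD_\ell}I_s(\tau) \qquad \text{whenever } -\infty \le \tau' \le \tau \le \ell,\]
for all holomorphic sections of either bundle over \(|\zeta| \le e^\ell\). It vanishes if \(f^*k\) is flat.

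\begin{proposition}\label{prop:defect}
Suppose \(\ell \ge 2\) and \(\varrho\Gamma(e^\ell) \le \rho_0\). Then \(\Ex\mcD_\ell \le C_d\ell\). Moreover, there is \(\epsilon_d > 0\) such that
\[\int_\varrho^{\varrho\Gamma(e^\ell)}\nu(\rho)\frac{d\rho}{\rho} \le \epsilon_d \quad\implies\quad \Ex\mcD_\ell \le (8r + 8)\ell + C_d.\]
\end{proposition}

The disc crosses a logarithmic range of scales of length about \(d\ell\), whereas the coefficient \(8r + 8\) is independent of \(d\).

\begin{proof}
\emph{Step 1: discs of fixed size.} On \(|\zeta| \le e^\tau\), solve \(\Delta\varphi = C|f^*F|\) with zero boundary values. Then \(e^\varphi|s|^2\) is subharmonic, so \(\mcD_\tau \le 2\sup|\varphi| \le C(\tau)\|f^*F\|_{L^2}\). By Lemma \ref{lem:price},
\begin{equation}\label{eq:second-moment}
\Ex\mcD_\tau^2 \le C(d, \tau).
\end{equation}

\emph{Step 2: the frequency.} Write \(\zeta = e^{\tau + i\vartheta}\), and let \(\phi(\tau)\) be the \(L^2\) norm of \(f^*F(\partial_\tau, \partial_\vartheta)\) on the circle. Put \(\beta(\tau) = 1\) if the holonomy around this circle is at distance more than \(1/2\) from the identity, and \(\beta(\tau) = 0\) otherwise. Let \(\Xi(\tau_0) = \int_{\tau_0}^\ell(\phi^2 + \beta)\,d\tau\).

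A non-zero holomorphic section satisfies \(\nabla_\tau s = Ds\), where \(D = -i\nabla_\vartheta\) is self-adjoint on each circle. Let \(\lambda = I_s'/2I_s = \langle Ds, s\rangle/I_s\). At a given \(\tau\), scale \(s\) so that \(I_s = 1\), and put \(x = \|(D - \lambda)s\|_{L^2}\). Then \(\sup|s|^2 \le 1 + Cx\) on the circle. Commuting \(\nabla_\tau\) with \(D\) gives
\[\lambda' \ge 2x^2 - \phi(1 + Cx) \ge x^2 - \phi - C\phi^2.\]
So \(\lambda' \ge -C(1 + \phi^2)\) always. If \(\beta = 0\), the spectrum of \(D\) lies within \(1/8\) of the integers. If in addition \(\lambda\) is at distance at least \(1/4\) from the integers, then \(x \ge 1/8\), and so \(\lambda' \ge -C\phi^2\).

Choose a smooth function \(\Psi\) with \(|\Psi(\lambda) - \lambda| \le 1\), whose derivative is non-negative, \(1\)-periodic, and zero within \(1/4\) of the integers. Then \(\Psi(\lambda)' \ge -C(\phi^2 + \beta)\) everywhere. Now suppose \(1 \le \tau_0 \le \ell/2\). At some point of \([\tau_0, 2\tau_0]\) we have \(2\lambda \ge -\mcD_{2\tau_0}/\tau_0\). Integrating from this point, we find
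\begin{equation}\label{eq:frequency}
\mcD_\ell \le \mcD_{2\tau_0} + \ell\big(\mcD_{2\tau_0}/\tau_0 + 4 + C\Xi(\tau_0)\big).
\end{equation}

\emph{Step 3: the disc is almost radial.} Let \(\tau \ge 0\) and \(\rho = \varrho\Gamma(e^\tau)\). We have \(|\zeta f' - d\cdot(f - p)| \le C_de^{-\tau}\rho\). Hence
\[|f^*F(\partial_\tau, \partial_\vartheta)| \le C_d\big(\rho|\iota_WF| + e^{-2\tau}\rho^2|F|\big),\]
and \(\Ex\phi^2 \le C_d(\nu(\rho) + e^{-\tau})\).

Next, deform the loop \(f(e^{\tau + i\vartheta})\) linearly to \(p + \varrho a_d\zeta^d\), which covers \(d\) times a circle as in Lemma \ref{lem:holonomy}. The area element of this homotopy is at most \(C_de^{-\tau}\rho^2\). Each of its points has a law supported in \(B_\rho\), with density at most \(C_d\rho^{-2n}\). By Lemma \ref{lem:price}, the two holonomies are conjugate up to an error of expected size \(C_de^{-\tau}\). Lemma \ref{lem:holonomy} now gives \(\Ex\beta \le C_d(\nu(\rho) + e^{-\tau})\). Thus
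\begin{equation}\label{eq:xi}
\Ex\,\Xi(\tau_0) \le C_d\Big(e^{-\tau_0} + \int_\varrho^{\varrho\Gamma(e^\ell)}\nu(\rho)\frac{d\rho}{\rho}\Big).
\end{equation}
Taking \(\tau_0 = 1\) proves the first claim.

\emph{Step 4: the conical case.} Suppose the second claim fails. Then there is a sequence along which the integral tends to zero, \(\ell \to \infty\), and \(\Ex\mcD_\ell/\ell > 8r + 8\). Here \(\nu(R\varrho) \to 0\) for every \(R \ge 1\). After rescaling by \(\varrho^{-1}\), a subsequence therefore converges to a cone on \(\C^n\).

For almost every \(a\), the curve \(f_a = \sum a_i\zeta^i\) misses \(\Sigma \cup \{0\}\), and \(\pi \circ f_a\) is general in the sense of Theorem \ref{thm:gm}. The pullback of \eqref{eq:cone} then has a holomorphic frame over \(\C\) in which the metric is uniformly equivalent to the diagonal one with entries \((1 + |\zeta|)^{2(d\mu - b_i)}\). So for the cone, \(\mcD_\tau \le 4r\tau + C(a)\) for all \(\tau \ge 0\). On each fixed disc the pulled back connections converge in \(C^0\). Their holomorphic structures are thus identified by complex gauge transformations tending uniformly to the identity. Hence \(\limsup\mcD_\tau \le 4r\tau + C(a)\) along the sequence, for each fixed \(\tau\).

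By \eqref{eq:xi}, we can fix \(\tau_1 \ge 1\) such that \(\limsup C\,\Ex\,\Xi(\tau_1) \le 1\). Apply \eqref{eq:frequency} both to \(\tau_1\) and to a fixed \(\tau_0 \ge \tau_1\). Using \eqref{eq:second-moment} for uniform integrability, we get
\[\limsup\frac{\Ex\mcD_\ell}{\ell} \le 5 + \limsup\Ex\min\Big\{\frac{\mcD_{2\tau_1}}{\tau_1},\ 8r + \frac{C(a)}{\tau_0}\Big\}.\]
The first entry of the minimum is bounded in \(L^2\), and \(C(a)\) is almost surely finite. For large \(\tau_0\) the right hand side is therefore at most \(8r + 7\), which is a contradiction.
\end{proof}

\subsection{Recovering the metric}

\begin{lemma}\label{lem:szego}
Suppose also that \(d_\infty(k, h_0) \le bT\). Let \(R = t^{\eta/d}\) with \(\eta > 0\), suppose \(\varrho\Gamma(R^2) \le \rho_0\), and write \(\mcD = \mcD_{2\log R}\). There is an integer \(m\), independent of \(t\), such that for large \(t\) and all \(v \in \C^r \setminus \{0\}\),
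\[\Big|\inf_s\int_0^{2\pi}\log|s(Re^{i\vartheta})|^2_{f^*k}\frac{d\vartheta}{2\pi} - \log|v|^2_{k(f(0))}\Big| \le 2\mcD + \log 4.\]
The infimum is over \(\C^r\)-valued polynomials of degree at most \(m\) with \(s(0) = v\).
\end{lemma}

\begin{proof}
Let \(k_R\) be the flat metric on \(|\zeta| \le R\) which agrees with \(f^*k\) on the boundary \cite{Don92}, and define \(k_{R^2}\) in the same way. Apply the definition of \(\mcD\) to parallel sections for these metrics and for their duals. At the origin, both metrics are then within a factor \(e^\mcD\) of \(k\). The lower bound follows, since \(\log|s|_{k_R}\) is subharmonic.

For the upper bound, let \(s\) be the \(k_{R^2}\)-parallel section with \(s(0) = v\). Then
\[I_s(\log R) \le e^\mcD I_s(2\log R) \le e^{2\mcD}|v|_k^2.\]
By the maximum principle, \(k_{R^2}\) is within a factor \(t^C\) of the standard metric, so \(|s| \le t^C|v|\) on \(|\zeta| \le R^2\). On \(|\zeta| = R\), the Taylor polynomial of degree \(m\) differs from \(s\) by at most \(t^CR^{-m}|v|_k\), measured with \(k\). This is at most \(|v|_k\) for large \(m\). Jensen's inequality completes the proof.
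\end{proof}

\begin{theorem}\label{thm:tame}
The function \(T^{-1}\log|e|^2_{k_q}\) is tame on the set of \((t, q, e)\) with \(t^{-b}q_0 \le q \le t^bq_0\) and \(|e|_{h_0} = 1\). Changing \(\omega\) changes it by a term which tends to zero uniformly as \(t \to \infty\).
\end{theorem}

\begin{proof}
By Lemma \ref{lem:gradient}, there is \(A \ge 3\) such that the matrix of \(k_q\) varies by a bounded factor on each ball of radius \(t^{-A}\). Fix \(d\) and a rational \(\eta \in (0, 1)\), and take \(R\) and \(m\) as in Lemma \ref{lem:szego}. Let \(J = \lceil A/\eta\rceil\) and \(\varrho_j = \Gamma(R)^{-j}\), which is comparable to \(t^{-j\eta}\). Let \(f_j\) be the random disc \eqref{eq:disc} with \(\varrho = \varrho_j\).

For \(z \in B_{\varrho_j}\) and \(v \ne 0\), define \(U_2(z, v) = \log|v|^2_{h_q(z)}\) and
\begin{equation}\label{eq:recursion}
U_j(z, v) = \Ex\Big[\inf_{\substack{\deg s \le m \\ s(0) = v}}\int_0^{2\pi}U_{j-1}\big(f_j(Re^{i\vartheta}), s(Re^{i\vartheta})\big)\frac{d\vartheta}{2\pi}\ \Big|\ f_j(0) = z\Big], \qquad 3 \le j \le J.
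\end{equation}
Finally, put \(U(p, v) = \Ex\,U_J(p + \varrho_Ja_0, v)\).

We claim that \(U_j/T\) is a tame function of \((t, q, p, z, v)\) for \(|v| = 1\). This is clear for \(j = 2\). In general \(U_{j-1}(z, s) = U_{j-1}(z, s/|s|) + \log|s|^2\). The mean of \(\log|s|^2\) over the circle is \(\log\sup|s|^2 + O(1)\), as the degree is bounded. So the infimum may be restricted to \(\sup|s| \le t^C\). Conditionally on \(a_0\), the vector \((a_1, \dots, a_d)\) is uniform in a ball of radius \((1 - |a_0|^2)^{1/2}\). The claim now follows from Lemma \ref{lem:integration}, and hence \(U/T\) is tame.

Let \(e_j\) be the expectation of \(\sup_v|U_j(z, v) - \log|v|^2_{k_q(z)}|\) at \(z = p + \varrho_ja_0\). By Lemma \ref{lem:fs}, \(e_2 \le C\eta T + C_d\). The point \(f_j(Re^{i\vartheta})\) has the same law as \(p + \varrho_{j-1}a_0\). So Lemma \ref{lem:szego} gives
\[e_j \le e_{j-1} + 2\,\Ex\,\mcD_{2\log R}(f_j) + \log 4.\]
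The \(j\)th step involves only the scales in \([\varrho_j, \varrho_{j-2}]\). By Lemma \ref{lem:price}, the second estimate of Proposition \ref{prop:defect} applies to all but \(C/\epsilon_d\) values of \(j\). We use the first estimate for the others. Since \(J\log R \le (A + 1)T/d\) and \(\varrho_J \le t^{-A}\), we conclude that
\[\big|U(p, v) - \log|v|^2_{k_q(p)}\big| \le e_J + O(1) \le (C/d + C_d\eta)T + O(1).\]
Here \(C\) is independent of \(d\) and \(\eta\), and \(C_d\) is independent of \(\eta\). Choosing first \(d\) large and then \(\eta\) small proves tameness. The recursion \eqref{eq:recursion} does not involve \(\omega\), and its parameters can be chosen to suit two K\"ahler metrics at once. This proves the last statement.
\end{proof}

By the min-max principle, \(T^{-1}\log\lambda\) is tame for each eigenvalue \(\lambda\) of \(k_q\) relative to \(h_0\), or relative to a second metric \(k_{q'}\). The same holds over \(X \setminus Z\) for the induced metrics on the \(E_i\) and \(Q_i\). Hence the distances \(d_2\) and \(d_\infty\) between \(k_q\), \(k_{q'}\) and \(h_0\), divided by \(T\), are tame. So is \(T^{-1}\log(|\sigma_S|^2_{k_q} + t^{-1})\), because \(|\sigma_S|_{h_0}\) is comparable to a semialgebraic function.

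\section{Bubbling threshold}\label{sec:threshold}

Let \(\tilde v\) be a \(q_0\)-hermitian endomorphism of \(V\), and let \(q(t) = q_0t^{\tilde v}\). The eigenvectors with eigenvalue at most \(w\) generate a subsheaf of \(E\), whose saturation we call \(\mcF_w\). The evaluation map respects the filtrations. Outside a proper subvariety \(Z'\) it has a filtered right inverse, which by the {\L}ojasiewicz inequality has norm at most \(C\dist(\cdot, Z')^{-C}\). This bounds \(\delta(h_{q(t)}, h_0t^{v_\mcF})\), and so also \(\sup\psi_{q(t)} - \psi_{q(t)}\). By Lemma \ref{lem:fs}, the tempered family \(k_\mcF(t) = k_{q(t)}\) satisfies
\begin{equation}\label{eq:model}
\delta\big(k_\mcF(t), h_0t^{v_\mcF}\big) \le C(1 + |\log\dist(\cdot, Z')|).
\end{equation}
Every filtration arises in this way with \(Z' = Z_\mcF\): choose \(L\) so that all \(\mcF_w \otimes L\) are globally generated, and filter \(V\) by their sections. By \eqref{eq:sup-distance}, \(k_\mcF\) is independent of the choices up to a bounded factor.

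For a metric \(k\), a saturated subsheaf \(S\) and \(0 < \epsilon < 1\), let
\[\Omega_\epsilon(S, k) = \{x \in X \mid |\sigma_S(x)|_k^2 \le t^{-\epsilon}\}.\]
Recall that \(\sup|\sigma_S|_k = 1\).

\begin{definition}\label{def:threshold}
The \emph{bubbling threshold} of \(\mcF\) is
\[\theta(\mcF) = \inf_{w, \epsilon}\ \liminf_{t \to \infty}\frac{-\log\mcH\big(\Omega_\epsilon(\mcF_w, k_\mcF(t))\big)}{\log t}.\]
\end{definition}

The threshold is unchanged if \(k_\mcF\) is modified by \(o(T)\) in \(d_\infty\). By Theorem \ref{thm:tame}, it is therefore independent of \(\omega\), and it is determined by Fubini-Study metrics through the recursion \eqref{eq:recursion}. The next two lemmas explain why content is the right notion of size.

\begin{lemma}\label{lem:content}
Let \(k\) be tempered, \(S \in \mcL\) and \(0 < \epsilon < 1\). There are \(A\) and \(C\) such that, for large \(t\), the set \(\Omega_\epsilon(S, k)\) is covered by balls of radii \(\rho_j \ge t^{-A}\) with \(\sum\rho_j^{2n-2} \le C\|K_k\|_1\).
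\end{lemma}

\begin{proof}
Let \(u = \log(|\sigma_S|^2 + t^{-1})\). By \eqref{eq:bochner}, \(\int u \ge -C\), and the measure \(\mu = |\Delta u|\) has mass at most \(C\|K_k\|_1\). By Lemma \ref{lem:gradient}, \(|\nabla u| \le t^A\) for some \(A\). For \(x \in \Omega_\epsilon(S, k)\), average Green's formula over \(B(x, t^{-A})\) to get
\[\epsilon T - C \le C\int(\dist(x, \cdot) + t^{-A})^{2-2n}\,d\mu \le C\int_{t^{-A}}^\infty\frac{\mu(B(x, \rho))}{\rho^{2n-2}}\frac{d\rho}{\rho}.\]
So \(\mu(B(x, \rho)) \ge C^{-1}\rho^{2n-2}\) for some \(\rho \ge t^{-A}\). Apply the Vitali covering lemma.
\end{proof}

\begin{lemma}\label{lem:cutoff}
If \(\Omega\) is compact and \(\mcH(\Omega) < a\), there is a smooth \(\chi \colon X \to [0, 1]\), equal to \(1\) near \(\Omega\), with \(\int(\chi + |\nabla\chi|^2 + |\Delta\chi|) \le Ca\).
\end{lemma}

\begin{proof}
A sum of bump functions gives \(\varphi \ge 0\), with \(\varphi \ge 2\) on \(\Omega\) and \(\int(\varphi + |\Delta\varphi|) \le Ca\). Then \(\int_{\varphi < 1}|\nabla\varphi|^2 = -\int\min(\varphi, 1)\Delta\varphi \le Ca\). Compose \(\varphi\) with a smooth function into \([0, 1]\) which vanishes at \(0\) and equals \(1\) on \([1, \infty)\).
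\end{proof}

\section{Stationary families}\label{sec:stationary}

\begin{definition}
A tempered family \(k\), defined for all large \(t\), is \emph{\(\epsilon\)-stationary} if
\[\limsup_{t \to \infty}\ \sup_{\tau \le t^{1-\epsilon}}\frac{d_2(P_\tau k(t), k(t))}{T} \le \epsilon.\]
A filtration \(\mcF\) is \emph{stationary} if \(k_\mcF\) is \(\epsilon\)-stationary for every \(\epsilon > 0\).
\end{definition}

The main result of this section is the following.

\begin{theorem}\label{thm:stationary}
A filtration \(\mcF\) is stationary if and only if it is paracomplemented and \(\theta(\mcF) \ge 1\).
\end{theorem}

We use the notation of Section \ref{subsec:subsheaves} for a Jordan-H\"older filtration. Given real numbers \(w_1, \dots, w_l\), maps out of \(Q_i\) are measured with the metric \(t^{w_i}H_i\), unless we say otherwise. Constants \(c, c_1, c_2\) depend only on \(r\).

\subsection{Almost holomorphic splittings}

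\begin{lemma}\label{lem:barrier}
Let \(k\) be tempered, and let \(a, \epsilon > 0\). Suppose that for large \(t\),
\begin{equation}\label{eq:det}
\sum_ir_iw_iT < \int\log\det(h_0^{-1}k) + \epsilon T.
\end{equation}
Suppose also that there are a compact set \(\Omega \supseteq Z\) with \(\mcH(\Omega) \le t^{-a}\), and locally Lipschitz right inverses \(g_i\) of \(E_i \to Q_i\) over \(X \setminus \Omega\), such that
\[|g_i|_k \le t^C, \qquad \int_{X \setminus \Omega}\log(1 + |g_i|_k^2) \le \epsilon T, \qquad \int_{X \setminus \Omega}|\delbar g_i|_k^2 \le t^{-a}.\]
Then for large \(t\), we have \(d_\infty(P_\tau k, k) \le c\epsilon T\) for all \(\tau \le t^{a - c\epsilon}\).
\end{lemma}

\begin{proof}
Consider the section \(G = (1, g_i)\) of \(\mcO \oplus \Hom(Q_i, E)\), with the metric induced by \(P_\tau k\). The Einstein constants of \(Q_i\) and \(E\) cancel. Let \(\psi_i = \log|G|^2\). The identity \(\nabla^*\nabla = 2\delbar^*\delbar + i\Lambda_\omega F\) gives, in the sense of distributions,
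\[(\partial_\tau - \Delta)\psi_i = 2\frac{|(\delbar G)^\perp|^2 - |(\partial G)^\perp|^2}{|G|^2} + 4\operatorname{Re}\delbar^*\Big(\frac{\langle\delbar G, G\rangle}{|G|^2}\Big),\]
where \(\perp\) denotes the component orthogonal to \(G\). Take \(\chi\) from Lemma \ref{lem:cutoff}. For as long as \(d_\infty(P_\tau k, k) \le c_1\epsilon T\), we have
\[\frac{d}{d\tau}\int(1 - \chi)\psi_i \le \int\psi_i|\Delta\chi| + C\int|\nabla\chi|^2 + C\int_{X \setminus \Omega}|\delbar g_i|^2_{P_\tau k} \le Ct^{c_1\epsilon - a}.\]
If in addition \(\tau \le t^{a - (c_1 + 1)\epsilon}\), it follows that \(\int(1 - \chi)\psi_i \le \epsilon T + 1\).

Let \(H\) be the metric on \(E\) over \(X \setminus \Omega\) which makes \(\bigoplus g_i\) an isometry. The eigenvalues of \(\log(H^{-1}P_\tau k)\) are at most \(\sum\psi_i\). Their sum is at least \(-\epsilon T - C\), by \eqref{eq:det}, because \(\log\det(h_0^{-1}P_\tau k)\) has bounded Laplacian and constant mean. Hence \(\int(1 - \chi)\delta(P_\tau k, H) \le c_2\epsilon T + C\), with \(c_2\) independent of \(c_1\). This holds at \(\tau = 0\) too, and \(\int\chi \le Ct^{-a}\). By \eqref{eq:sup-distance}, \(d_\infty(P_\tau k, k) \le 2c_2\epsilon T + C\). Take \(c_1 = 3c_2\), and use continuity in \(\tau\).
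\end{proof}

\begin{corollary}\label{cor:log}
For \(\tau \ge 2\) and \(h \in \Met\), we have
\[d_\infty(P_\tau h_0, h_0) \le C\log\tau, \qquad \|K_{P_\tau h}\|_\infty \le C\frac{d_2(h, h_0) + \log\tau}{\tau}.\]
\end{corollary}

\begin{proof}
Let \(\mcF\) be the Jordan-H\"older filtration with weights \(w_i = i\). Let \(k = k_\mcF\), and let \(g_i\) be the \(h_0\)-orthogonal lift of \(Q_i\). The form \(\delbar g_i\) takes values in \(E_{i-1}\). By \eqref{eq:log-poles} and \eqref{eq:model}, both \(|g_i|_k^2\) and \(t|\delbar g_i|_k^2\) are at most \(C\dist(\cdot, Z)^{-C}\). The closed \(t^{-a}\)-neighbourhood of \(Z\) has content \(O(t^{-2a})\). So Lemma \ref{lem:barrier} applies for small \(a\) and every \(\epsilon\), and gives \(d_\infty(P_\tau k, k) = O(T)\) for \(\tau \le t^{a/2}\). The first claim follows, since \(P_\tau\) does not increase distances. The second follows from Lemma \ref{lem:smoothing} at time \(\tau - 1\), and Proposition \ref{prop:standard}(i).
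\end{proof}

\subsection{Ladders}

The hypotheses of Lemma \ref{lem:barrier} involve derivatives, which Theorem \ref{thm:tame} does not control. We now replace them by conditions on norms and contents alone.

Fix numbers \(w_i\) and an integer \(N \ge 1/\epsilon\). For each \(i\), fix a term \(S_i \subseteq E_{i-1}\) of the Jordan-H\"older filtration, and a holomorphic right inverse \(\iota_i\) of \(E_i/S_i \to Q_i\) over \(X \setminus Z\).

\begin{definition}
An \emph{\(\epsilon\)-ladder} for a tempered family \(k\) consists of these data, together with tempered families \(k_{i,m}\) for \(1 \le m \le N\), with \(k_{i,N} = k\). We require \eqref{eq:det} and the following to hold for large \(t\).
\begin{enumerate}[(L1)]
\item \(d_\infty(k_{i,m}, k_{i,m+1}) < \epsilon T\) for \(m < N\).
\item \(\int\log\tr\big((k_{i,m}|_{S_i})^{-1}k|_{S_i}\big) < (m/N - 1 + \epsilon)T\), if \(S_i \ne 0\).
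\item \(\int\log|\iota_i|^2 < (w_i + \epsilon)T\), where the norm is taken from \(h_0\) to \(k_{i,m}\).
\item \(\mcH(\Omega_\epsilon(S_i, k_{i,m})) < t^{\epsilon - m/N}\).
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:ladder}
For small \(\epsilon\), a family with an \(\epsilon\)-ladder is \(c\epsilon\)-stationary.
\end{proposition}

\begin{proof}
We fix \(i\) and drop it from the notation. Let \(\sigma = \sigma_S\), with norms taken using \(k_m\), and let \(\Omega_m = Z \cup \Omega_\epsilon(S, k_m)\). Let \(g_m\) be the lift of \(\iota\) which is \(k_m\)-orthogonal to \(S\).

If \(p = \rk S > 0\), regard \(\sigma\) as a section of \(\Lambda^{p-1}E \otimes E \otimes (\det S)^{-1}\), and use \(k_m\) on the first factor and \(k\) on the second. Its squared norm is then a constant multiple of \(|\sigma|^2\tr((k_m|_S)^{-1}k|_S)\). The holomorphic map \(\iota \wedge \sigma\) has norm \(|\sigma||g_m|_{k_m}\). Apply \eqref{eq:mean-value} to these two sections, using (L2), (L3) and \eqref{eq:log-poles}. Outside \(\Omega_m\), we get
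\begin{equation}\label{eq:rungs}
k|_S \le Ct^{m/N - 1 + 2\epsilon}k_m|_S, \qquad |g_m|^2_{k_m} \le Ct^{2\epsilon}.
\end{equation}
Both \(\delbar g_m\) and \(g_{m+1} - g_m\) take values in \(S\), and \(|\delbar g_m|_{k_m} \le |g_m|_{k_m}|\nabla\sigma|/|\sigma|\). By \eqref{eq:rungs} and (L1), outside \(\Omega_m \cup \dots \cup \Omega_N\) we have
\begin{equation}\label{eq:rungs2}
|\delbar g_m|_k^2 \le Ct^{m/N - 1 + 5\epsilon}|\nabla\sigma|^2_{k_m}, \qquad |g_{m+1} - g_m|_k^2 \le Ct^{m/N - 1 + 5\epsilon}.
\end{equation}

Use (L4) and Lemma \ref{lem:cutoff}, and take maxima. This gives Lipschitz functions \(1 = \chi_0 \ge \chi_1 \ge \dots \ge \chi_N = 0\), such that for \(1 \le m < N\), the function \(\chi_m\) equals \(1\) near \(\Omega_m \cup \dots \cup \Omega_N\) and \(\|\chi_m\|^2_{W^{1,2}} \le Ct^{\epsilon - m/N}\). On \(X \setminus \Omega_N\), put \(g = \sum_{m=1}^N(\chi_{m-1} - \chi_m)g_m\). This is a lift of \(\iota\), and
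\[\delbar g = \sum_{m=1}^N(\chi_{m-1} - \chi_m)\delbar g_m + \sum_{m=1}^{N-1}\delbar\chi_m \otimes (g_{m+1} - g_m).\]
The terms with index \(m\) are supported where \eqref{eq:rungs2} holds. By \eqref{eq:mean-value},
\[\int\chi_{m-1}^2|\nabla\sigma|^2_{k_m} \le Ct^{2\epsilon - m/N}.\]
Hence \(\int|\delbar g|_k^2 \le Ct^{7\epsilon - 1}\). Summing the differences \(g_{m+1} - g_m\) down from \(g_N\) gives \(|g|_k^2 \le Ct^{5\epsilon}\). Now apply Lemma \ref{lem:barrier}, with \(a = 1 - 8\epsilon\), with \(6\epsilon\) in place of \(\epsilon\), and with \(\Omega\) the union over \(i\) of the sets \(\Omega_N\).
\end{proof}

\subsection{Proof of Theorem \ref{thm:stationary}}

If all \(\mcF_w\) lie in \(\mcL\), we refine \(\mcF\) to a Jordan-H\"older filtration. Let \(w_i\) be the weight of \(Q_i\), and let \(S_i = \mcF_{w_i - 1}\). Then \(\mcF\) is paracomplemented if and only if each \(E_i/S_i \to Q_i\) has a holomorphic right inverse \(\iota_i\) over \(X \setminus Z\).

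Suppose that \(\mcF\) is paracomplemented with \(\theta(\mcF) \ge 1\). Given \(\epsilon\), take \(N\) large and put
\[k_{i,m} = t^{(1 - m/N)w_i}k_\mcF(t^{m/N}).\]
The weights on \(S_i\) are at most \(w_i - 1\), and those on \(E_i\) are at most \(w_i\). So \eqref{eq:model} gives \eqref{eq:det} and (L1)--(L3). The inequality \(\theta \ge 1\) gives (L4). By Proposition \ref{prop:ladder}, \(\mcF\) is stationary.

Conversely, suppose that \(\mcF\) is stationary. Let \(k = P_{t^{1 - \epsilon(t)}}k_\mcF(t)\), with \(\epsilon(t) \to 0\) sufficiently slowly. By Corollary \ref{cor:log} and \eqref{eq:sup-distance},
\[d_\infty(k, k_\mcF) = o(T), \qquad \|K_k\|_\infty \le t^{-1 + o(1)}.\]

\emph{The subsheaves lie in \(\mcL\).} We follow \cite[Section 5]{Sim88}. The endomorphisms \(\xi = T^{-1}\log(h_0^{-1}k)\) are uniformly bounded, and converge to \(v = v_\mcF\) in \(L^2\). By convexity, \(M(k) \le \|K_k\|_2d_2(k, h_0) = o(1)\), and so \(M(h_0e^{A\xi}) \le o(1)\) for each fixed \(A > 0\). Donaldson's formula \cite{Don87} writes \(M(h_0e^\xi)\) as \(\int\tr(\xi K_{h_0})\) plus the integral of a positive quadratic form in \(\delbar\xi\), with coefficients continuous in \(\xi\). By weak lower semicontinuity, \(M(h_0e^{Av}) \le 0\). Let \(u_1 < u_2 < \cdots\) be the weights of \(\mcF\), and let \(\pi_j\) be the \(h_0\)-orthogonal projection onto \(\mcF_{u_j}\). The same formula gives
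\[0 \ge \lim_{A \to \infty}\frac{M(h_0e^{Av})}{A} = \sum_j(u_{j+1} - u_j)\Big(\|\delbar\pi_j\|_2^2 - \int\tr(K_{h_0}\pi_j)\Big).\]
Each bracket is a positive multiple of the difference between the slopes of \(E\) and \(\mcF_{u_j}\). By semistability they all vanish. Lemma \ref{lem:content} now shows that \(\theta(\mcF) \ge 1\).

\emph{The extensions split.} Let \(g\) be the \(k\)-orthogonal lift of \(Q_i\) to \(E_i\), and let \(\bar g\) be its image in \(E_i/S_i\). Here we use \(h_0\) on \(Q_i\). Let \(U \subset X \setminus Z\) be compact. By \eqref{eq:chern-weil} and \eqref{eq:model}, \(\int_U|\delbar g|_k^2 \le t^{w_i - 1 + o(1)}\). All weights on \(E_i/S_i\) are strictly larger than \(w_i - 1\). Hence \(\int_U|\delbar\bar g|^2_{h_0} \to 0\).

Consider smooth complete intersection curves of fixed degrees which miss \(Z\). By Fubini's theorem, on almost every such curve \(\delbar\bar g \to 0\) in \(L^2\) along a subsequence. As \(\delbar\) has closed range on a compact curve, \(E_i/S_i \to Q_i\) splits holomorphically there. Choose the degrees large enough that sections of the reflexive sheaves \((Q_i^* \otimes E_i/S_i)^{**}\) and \((Q_i^* \otimes Q_i)^{**}\) restrict bijectively to a general such curve. This is possible by the Enriques-Severi-Zariski lemma. The splitting then extends over \(X \setminus Z\), and \(\mcF\) is paracomplemented. \qed

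\section{Asymptotics of the flow}\label{sec:asymptotics}

Define
\[R_E = \liminf_{t \to \infty}\frac{1}{T}\inf\big\{d_2(h_0, k) \mid \|K_k\|_\infty \le t^{-1}\big\}.\]
This is finite, by Corollary \ref{cor:log}. We call a family \(k\) \emph{\(\epsilon\)-optimal} if it is \(\epsilon\)-stationary and \(\limsup d_2(h_0, k)/T \le R_E + \epsilon\).

\subsection{From a sequence to all scales}

\begin{proposition}\label{prop:curve}
For every \(\epsilon > 0\) there are a line bundle \(L\), and a semialgebraic curve \(q(t)\) of inner products on \(H^0(E \otimes L)\), such that \(k_{q(t)}\) is \(\epsilon\)-optimal.
\end{proposition}

\begin{proof}
Choose metrics \(k\), along a sequence of \(t \to \infty\), with \(\|K_k\|_\infty \le t^{-1}\) and \(d_2(h_0, k)/T \to R_E\). They form a tempered family, by \eqref{eq:sup-distance}. We first construct a ladder along this sequence.

Fix a Jordan-H\"older filtration, and take \(S_i = E_{i-1}\) and \(\iota_i = \id\). By Lemma \ref{lem:stability}, after passing to a subsequence, \(T^{-1}\log((h_0|_{Q_i})^{-1}k|_{Q_i})\) converges boundedly in measure to a scalar \(w_i\). This gives \eqref{eq:det}.

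Fix \(i\), and write \(\sigma = \sigma_{S_i}\) and \(\pi = \pi_{S_i}\), both taken with respect to \(k\). Define smooth metrics
\[k_m' = k\big(\id + t^{1 - m/N}|\sigma|^2\pi\big).\]
So \(k_m'\) rescales \(S_i\) by \(e^\varphi\), where \(\varphi = \log(1 + t^{1 - m/N}|\sigma|^2)\), and it leaves the quotient metric unchanged. The block decomposition of the curvature with respect to \(S_i \oplus S_i^\perp\) gives
\[|K_{k_m'}| \le C\big(e^\varphi(|K_k| + |\delbar\pi|^2) + |\Delta\varphi| + |\nabla\varphi|^2\big).\]
By \eqref{eq:bochner}, \(\|\Delta\varphi\|_1 \le C/t\), and hence \(\|\nabla\varphi\|_2^2 \le CT/t\). Together with \eqref{eq:chern-weil}, this shows that \(\|K_{k_m'}\|_1 \le CTt^{-m/N}\). For \(m < N\), put \(k_{i,m} = P_1k_m'\). Then
\[\|K_{k_{i,m}}\|_\infty \le CTt^{-m/N}, \qquad d_1(k_{i,m}, k_m') = o(1).\]
We have \(d_\infty(k_m', k_{m+1}') \le \sqrt r\,T/N\) and \(d_\infty(k_N', k) \le \sqrt r\), so (L1) holds for large \(N\). Condition (L2) holds because \(\int\log|\sigma|^2 \ge -C\), and (L3) holds by the choice of \(w_i\). Lemma \ref{lem:content} gives (L4). Each of the inequalities \eqref{eq:det} and (L1)--(L3) holds with room to spare.

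By Lemma \ref{lem:fs-converse}, we may pass to a subsequence and choose \(L\) so that \(k\) and the \(k_{i,m}\) are at bounded distance from metrics \(k_q\) and \(k_{q_{i,m}}\). All of these inner products lie between \(t^{-b}q_0\) and \(t^bq_0\), for some \(b\). Now regard \(y = (q, q_{i,m})\) as a variable subject to these bounds. By Theorem \ref{thm:tame} and Lemma \ref{lem:integration}, the conditions \eqref{eq:det}, (L1)--(L3) and \(d_2(h_0, k_q) < (R_E + \epsilon)T\), divided by \(T\), are inequalities between tame functions.

For (L4), Theorem \ref{thm:tame} provides a semialgebraic family of sets \(\Omega\) such that, for large \(t\),
\[\Omega_\epsilon(S_i, k_{q_{i,m}}) \subseteq \Omega \subseteq \Omega_{\epsilon/2}(S_i, k_{q_{i,m}}).\]
Along our sequence, \(\Omega \subseteq \Omega_{\epsilon/3}(S_i, k_{i,m})\). Round up the radii given by Lemma \ref{lem:content}. For suitable \(A\) and \(N'\), this gives \(\mcH_{A,N'}(\Omega) \le t^{\epsilon/2 - m/N}\). The inequality \(\mcH_{A,N'}(\Omega) + t^{-1} < t^{\epsilon - m/N}\) implies (L4), and it is tame by Lemma \ref{lem:content-tame}.

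By Lemma \ref{lem:transfer}, all of these conditions hold along a semialgebraic curve \(y(t)\). Proposition \ref{prop:ladder} shows that \(k_{q(t)}\) is \(c\epsilon\)-optimal.
\end{proof}

\subsection{The optimal filtration}

Given a sequence \(t_j \to \infty\) and a non-principal ultrafilter, let \((\mathcal Y, d, o)\) be the ultralimit of the pointed spaces \((\Met, d_2/\log t_j, h_0)\). It is a complete CAT(0) space \cite[Chapter II.3]{BH99}. By Corollary \ref{cor:log}, for \(a > 0\) the maps \(P_{t^a}\) induce commuting \(1\)-Lipschitz maps \(P^a\) of \(\mathcal Y\). Let \(\mathcal C_a\) be the set of points fixed by \(P^{a'}\) for all \(a' < a\). It is closed and convex, as \(\mathcal Y\) is CAT(0). By Corollary \ref{cor:log}, flowing for time \(t^a\) reduces the mean curvature to \(O(Tt^{-a})\). Therefore
\begin{equation}\label{eq:cone-facts}
P^a(\mathcal Y) \subseteq \mathcal C_a, \qquad d(o, \mathcal C_a) \ge aR_E.
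\end{equation}

\begin{lemma}\label{lem:midpoint}
If \(k\) and \(k'\) are \(\epsilon\)-optimal, with \(\epsilon < 1\), then \(\limsup d_\infty(k, k')/T \le C\epsilon^{1/4}\). The constant depends only on \(R_E\).
\end{lemma}

\begin{proof}
Let \(y, y'\) be the corresponding points of \(\mathcal Y\), with distance \(D\) and midpoint \(z\). The point \(P^{1-\epsilon}z\) is within \(D/2 + \epsilon\) of both \(y\) and \(y'\). By the CAT(0) inequality, it is within \((D\epsilon + \epsilon^2)^{1/2}\) of \(z\). So \(d(o, z) \ge R_E - C\sqrt\epsilon\), by \eqref{eq:cone-facts}. Using the CAT(0) inequality again,
\[D^2/4 \le (R_E + \epsilon)^2 - d(o, z)^2 \le C\sqrt\epsilon.\]
The sequence \(t_j\) was arbitrary, so the lemma follows from \eqref{eq:sup-distance}.
\end{proof}

\begin{proposition}\label{prop:optimal}
Every stationary filtration has norm at least \(R_E\), and exactly one has norm \(R_E\).
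\end{proposition}

\begin{proof}
Any two filtrations have a common splitting at the generic point. Let \(D(\mcF, \mcF')\) be the Euclidean distance between their weight vectors in such a splitting. By \eqref{eq:model} and dominated convergence, \(d_2(k_\mcF, k_{\mcF'})/T \to D(\mcF, \mcF')\). So the lower bound follows from \eqref{eq:cone-facts}, and uniqueness from Lemma \ref{lem:midpoint}.

The metric \(D\) is complete. Indeed, the ordered weights of a Cauchy sequence converge. After replacing them by their limits, \(D\) takes only finitely many values on the sequence, which is therefore eventually constant.

For existence, take \(q(t)\) from Proposition \ref{prop:curve}. This curve need not stay near a geodesic ray, so we average it. Truncate the Puiseux expansion of a square root of the dual form \(q(t)^{-1}\). Up to a bounded factor, we get \(q(t)^{-1}(\xi) = |\sum_\alpha t^\alpha A_\alpha\xi|^2\) for \(\xi \in V^*\), with finitely many terms, say \(J\). By the invertibility of the Vandermonde matrix,
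\[\bar q(t)^{-1}(\xi) := \sum_{j=0}^{J-1}q(2^jt)^{-1}(\xi) \quad\text{is comparable to}\quad \sum_\alpha t^{2\alpha}|A_\alpha\xi|^2.\]
Filter \(V^*\) by the subspaces \(\bigcap_{\alpha > \beta}\ker A_\alpha\). We see that \(\bar q(t)\) is within a bounded factor of \(q_0t^{\tilde v}\), for some \(\tilde v\). Let \(\mcF_\epsilon\) be the induced filtration of \(E\).

The dual of a Fubini-Study metric is linear in \(q^{-1}\). So, pointwise,
\[\delta(h_{\bar q(t)}, h_{q(t)}) \le \sqrt r\max_j\delta(h_{q(2^jt)}, h_{q(t)}) + O(1).\]
Each family \(k_{q(2^jt)}\) is \(\epsilon\)-optimal. By Lemmas \ref{lem:fs} and \ref{lem:midpoint}, \(\limsup d_2(k_{\mcF_\epsilon}, k_{q(t)})/T \le C\epsilon^{1/4}\), with \(C\) independent of \(\epsilon\). Hence \(k_{\mcF_\epsilon}\) is \(C\epsilon^{1/4}\)-optimal. By Lemma \ref{lem:midpoint} again, the \(\mcF_\epsilon\) are Cauchy as \(\epsilon \to 0\). Their limit is stationary, with norm at most \(R_E\).
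\end{proof}

\subsection{Length of the flow line}

Let \(h(t) = P_th_0\) and \(e(t) = \|K_{h(t)}\|_2\).

\begin{lemma}\label{lem:length}
We have \(\int_0^te = O(\log t)\).
\end{lemma}

\begin{proof}
We may suppose \(e > 0\). Let \(\pi_i\) be the \(h(t)\)-orthogonal projection onto \(E_i\). We claim that for large \(t\),
\begin{equation}\label{eq:length}
e \le C\Big(\sum_i\|\delbar\pi_i\|_2^2 + e^{-2}\|\nabla K\|_2^2\Big).
\end{equation}
Suppose not, and put \(\kappa = K/e\). Along a sequence of times tending to infinity, \(\|\nabla\pi_i\|_2^2\) and \(\|\nabla\kappa\|_2^2\) are \(o(e)\). By the Kato and Poincar\'e inequalities, \(|\kappa| \to 1\) in \(L^2\). So \(\phi = \kappa/\max(1, |\kappa|)\) is bounded, with \(\|\phi - \kappa\|_2 \to 0\) and \(\|\nabla\phi\|_2^2 = o(e)\).

On endomorphisms, \([K, \cdot\,] = \partial^*\partial - \delbar^*\delbar\). Thus
\[\Big|\int\langle[K, \pi_i], [\phi, \pi_i]\rangle\Big| \le \|\nabla\pi_i\|_2\|\nabla[\phi, \pi_i]\|_2 = o(e).\]
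Hence \([\phi, \pi_i] \to 0\) in \(L^2\), so the off-diagonal blocks of \(\phi\) tend to zero. For the \(i\)th diagonal block, take \(g\) from Lemma \ref{lem:stability}. The bounded endomorphism \(g^*\phi g\) of \(Q_i\) has derivative tending to zero in \(L^2\), so it subconverges to a scalar. This scalar is zero, since \(\int\tr(\kappa(\pi_i - \pi_{i-1})) \to 0\) by \eqref{eq:chern-weil}. Therefore \(\phi \to 0\) in \(L^2\), which contradicts \(\|\kappa\|_2 = 1\). This proves \eqref{eq:length}.

By \eqref{eq:chern-weil} and Proposition \ref{prop:standard}, the bracket in \eqref{eq:length} is the time derivative of
\[-\frac12\sum_i\int\log\det\big((h_0|_{E_i})^{-1}h|_{E_i}\big) - \log e.\]
The sum is \(O(\log t)\), by Corollary \ref{cor:log}. So the initial part of \([0, t]\) on which \(e \ge 1/t\) contributes \(O(\log t)\) to the integral. The rest contributes at most \(1\).
\end{proof}

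\subsection{Proof of the main result}

\begin{theorem}\label{thm:main}
Among the paracomplemented filtrations with \(\theta \ge 1\) there is a unique one \(\mcF\) of least norm. Every solution of the flow satisfies
\[d_\infty\big(h(t), k_\mcF(t)\big) = o(\log t).\]
Consequently, all the statements of Theorem \ref{thm:main-intro} hold.
\end{theorem}

\begin{proof}
The first statement follows from Theorem \ref{thm:stationary} and Proposition \ref{prop:optimal}, and \(\|\mcF\| = R_E\). Any two solutions stay at bounded distance, so we may take \(h(t) = P_th_0\).

Fix any sequence \(t_j \to \infty\), and work in \(\mathcal Y\). The metrics \(h(t^a)\) define points \(x(a) = P^ao\), with \(x(0) = o\). The metrics \(k_\mcF(t^a)\) define a geodesic ray \(\gamma(a)\) from \(o\), of speed \(R_E\). Since \(\mcF\) is stationary, \(\gamma(a) \in \mathcal C_a\). Letting \(a'\) decrease to \(a\) in \(P^a\gamma(a') = \gamma(a')\) shows that \(P^a\) fixes \(\gamma(a)\). Put \(D(a) = d(x(a), \gamma(a))\).

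Let \(0 \le a < a'\). We have \(P^{a'}x(a) = x(a')\), since the maps commute and \(x(a') \in \mathcal C_{a'}\). As \(P^{a'}\) is \(1\)-Lipschitz,
\[D(a') \le d(x(a), \gamma(a')).\]
By \eqref{eq:cone-facts}, \(\gamma(a')\) is the point of \(\mathcal C_{a'}\) nearest to \(o\), and hence also the point nearest to \(\gamma(a)\). Projection onto a closed convex set is \(1\)-Lipschitz, so
\[D(a') \le d(x(a'), \gamma(a)).\]
The CAT(0) quadrilateral inequality \cite[Section 2.1]{KS93} states that
\[d(x, y')^2 + d(x', y)^2 \le d(x, y)^2 + d(x', y')^2 + 2d(x, x')d(y, y').\]
Combining these three inequalities, we get
\[D(a')^2 \le D(a)^2 + 2R_E(a' - a)\,d(x(a), x(a')).\]
Divide \([0, 1]\) into \(J\) equal intervals and sum. By Lemma \ref{lem:length}, \(D(1)^2 \le C/J\). Hence \(D(1) = 0\). As the sequence was arbitrary, \(d_2(h(t), k_\mcF(t)) = o(T)\), and \eqref{eq:sup-distance} gives the same for \(d_\infty\).

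By \eqref{eq:model}, \(\delta(h(t), h_0t^{v_\mcF}) = o(T)\) uniformly on compact subsets of \(X \setminus Z_\mcF\). This implies the formula in Theorem \ref{thm:main-intro}, as the logarithm is \(1\)-Lipschitz in non-positive curvature. Finally, recall that \(k_\mcF(t) = k_{q(t)}\) with \(q(t) = q_0t^{\tilde v}\). Replacing the eigenvalues of \(\tilde v\) by nearby rational numbers makes \(q(t)\) semialgebraic, and changes \(k_{q(t)}\) by an arbitrarily small multiple of \(T\) in \(d_\infty\). A tame function of \(t\) alone has a limit. So by Theorem \ref{thm:tame}, \(T^{-1}\log|e|^2_{h(t)}\) converges for every non-zero \(e \in E\), to a limit depending only on \(e\) and \(\mcF\). The conditions defining \(\mcF\) involve \(\omega\) only through \(\mcL\).
\end{proof}

\section{Examples}\label{sec:example}

We prove Theorem \ref{thm:example}. On \(\P^2\), let \(E_0\) be the cohomology of the monad
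\[\mcO(-1) \xrightarrow{(y_1,\, y_2,\, y_0,\, 0)^t} \mcO^4 \xrightarrow{(-y_2,\, y_1,\, 0,\, y_0)} \mcO(1).\]
It is a vector bundle with trivial determinant. The section \(s = (0, 0, 1, 0)^t\) has a single simple zero, at \([1:0:0]\). For \(0 < \lambda \le 1\), let \(\kappa_\lambda\) be the metric induced by \(\operatorname{diag}(1, 1, \lambda^2, \lambda^{-2})\). In the affine coordinates \(y = (y_1, y_2)\), this is the standard instanton of scale \(\lambda\), and
\begin{equation}\label{eq:instanton}
|s|^2 = \frac{\lambda^2|y|^2}{|y|^2 + \lambda^2}, \qquad |F| \le \frac{C\lambda^2}{(|y|^2 + \lambda^2)^2}.
\end{equation}
Away from \([1:0:0]\), its curvature is bounded uniformly in \(\lambda\).

Let \(f_1, f_2\) be forms of degree \(d\) in \(x_1, \dots, x_n\) which define \(Z \subset \P^n\). Let \(f_0\) be a general form of degree \(d\) in \(x_0, \dots, x_n\). Let \(X\) be the blow-up of \(\P^n\) along the smooth subvariety \(f_0 = f_1 = f_2 = 0\). Then \([f_0 : f_1 : f_2]\) is a morphism \(X \to \P^2\), whose fibre over \([1:0:0]\) is \(Z\). Pulling back \(E_0\) gives a bundle
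\[0 \to \mcO \xrightarrow{s} E \to I_Z \to 0.\]
It is semistable for every K\"ahler metric, and \(\mcL = \{0, \mcO, E\}\). Shifting all weights by a constant changes neither condition in Theorem \ref{thm:main}. So we need only consider the filtration \(\mcF\) with weights \(-w\) and \(w\), which is paracomplemented if and only if \(w \ge 1/2\).

Put \(\lambda^2 = t^{-w}\), and write \(\kappa\) for the pullback of \(\kappa_\lambda\). Off \(Z\), it is within a locally bounded factor of \(h_0t^{v_\mcF}\). We claim that
\begin{equation}\label{eq:potential}
\sup_{x \in X}\int\dist(x, \cdot)^{2-2n}|K_\kappa| \le C.
\end{equation}
Near a point of \(Z\) other than the vertex, \(y_1\) and \(y_2\) are part of a coordinate system. Integrating out the other coordinates reduces the bound to that of
\[\int_{\C^2}|y - y'|^{-2}\lambda^2(|y|^2 + \lambda^2)^{-2}\,dy,\]
which is bounded in \(y'\) and \(\lambda\) by scaling.

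Near the vertex, choose coordinates \(z\) in which \(y = (f_1(z), f_2(z))\), and let \(\rho_\lambda = \lambda^{1/d}\). On \(|z| \le \rho_\lambda\) we have \(|K_\kappa| \le C\rho_\lambda^{-2}\), which makes a bounded contribution. A dyadic shell of radius \(\rho \ge \rho_\lambda\) rescales to the previous situation, with \(\lambda' = \lambda\rho^{-d}\) in place of \(\lambda\). The shells adjacent to \(x\) contribute a bounded amount. Each of the others contributes at most \(C\lambda'^2\log(2/\lambda')\), and these terms have bounded sum. This proves \eqref{eq:potential}.

By Proposition \ref{prop:standard}(i), \(P_1\kappa\) is tempered and \(d_\infty(P_1\kappa, \kappa) \le C\). Dominated convergence and \eqref{eq:sup-distance} then give \(d_\infty(\kappa, k_\mcF) = o(T)\). So we may compute \(\theta\) using \(\kappa\). By \eqref{eq:instanton}, \(\Omega_\epsilon(\mcO, \kappa)\) is a set \(\{|y| \le u\}\), with \(u\) comparable to \(\lambda t^{-\epsilon/2}\).

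This set contains a tube of radius comparable to \(u\) around a smooth piece of \(Z\). It also contains a ball of radius comparable to \(u^{1/d}\) around the vertex. Projecting to \(\R^{2n-2}\), we see that its content is at least a multiple of \(u^\alpha\), where \(\alpha = \min\{2, (2n - 2)/d\}\). On the other hand, its part in a shell of radius \(\rho \ge u^{1/d}\) has content at most \(C\rho^{2n-2}(u\rho^{-d})^2\). Summing over the shells gives the upper bound \(Cu^\alpha|\log u|\). Therefore
\[\theta(\mcF) = \frac{w\alpha}{2} = w\min\Big\{1, \frac{n-1}{d}\Big\}.\]
The least \(w \ge 1/2\) with \(\theta(\mcF) \ge 1\) is \(\max\{1, d/(n-1)\}\). Theorem \ref{thm:example} now follows from Theorem \ref{thm:main}. \qed

\end{document}
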